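\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\sg}{\widehat\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Recovery of piecewise smooth Lam\'e parameters and density\\ without geometric conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an isotropic elastic medium in $\RR^3$ with piecewise smooth Lam\'e parameters and density. We prove that waves generated and observed outside the unknown region determine all three parameters, with no condition on the rays or on the shape of the unknown interfaces, which may have edges and corners. This removes the convex foliation condition and the known density from a theorem of Caday, de Hoop, Katsnelson and Uhlmann. More precisely, measurements on any open set during a time $2T$ determine the medium up to shear travel time $T$ from that set. We also prove uniqueness from one frequency and one arbitrarily small boundary patch.
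\end{abstract}

\section{Introduction}

Can the material parameters of a body be found from the waves that it scatters? For the scalar wave equation with smooth coefficients, Belishev's boundary control method \cite{Bel}, together with Tataru's unique continuation theorem \cite{Tat}, gives uniqueness whatever the behavior of the rays. Scattering control gives a counterpart for piecewise smooth speeds \cite{CHKUscalar}. Both methods use the fact that waves propagate, and their vanishing spreads, at one and the same speed.

Elastic waves have two speeds. They solve $Qu=0$, where
\[
Q=\rho\p_t^2-L,\qquad Lu=\nabla\cdot\big(\lambda(\dv u)I+2\mu\sg u\big),\qquad \sg u=\tfrac12(\nabla u+\nabla u^T).
\]
Supports grow at the speed $c_P=\sqrt{(\lambda+2\mu)/\rho}$, while unique continuation proceeds at $c_S=\sqrt{\mu/\rho}$. For smooth parameters, uniqueness was therefore first proved by following rays: by Rachele \cite{Rach1,Rach2} in the absence of caustics, and by Stefanov, Uhlmann and Vasy \cite{SUV1} and Zhai \cite{Zhai} under a convex foliation condition. Recent preprints of OpenAI \cite{OAel} and of Diao and Durdiev \cite{DD} solve the smooth static problem with data on the whole boundary. Diao, Dong, Durdiev and Zhou \cite{DDDZ} then recovered $\lambda,\mu\in C^{16}$ and $\rho\in C^{15}$ with no geometric condition. They also use the whole boundary, either at one frequency or during more than twice the time that shear waves need to fill the body. With static data on an arbitrary patch, uniqueness was known for $\mu$ close to a constant \cite{IUY}.

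None of these results allows interfaces. Caday, de Hoop, Katsnelson and Uhlmann \cite{CHKU} recovered piecewise smooth $\lambda,\mu$ when $\rho=1$, assuming that the interfaces lie in leaves of a foliation that is convex for both speeds. Under such a condition, the speeds were recovered for variable $\rho$ in \cite{SUV2}, and the density off the set $\{c_P=2c_S\}$ in \cite{BHKU}. Piecewise analytic parameters are treated in \cite{HNZ}.

We show that no geometric condition is needed. Let $\Omega\subset\RR^3$ be a bounded open set. The \emph{outside measurement operator} $\mathcal F$ of \cite{CHKU} takes Cauchy data supported outside $\overline\Omega$ to the resulting wave, restricted to the complement of $\overline\Omega$. Objects attached to a second medium carry a tilde.

\begin{theorem}\label{t:intro}
If two piecewise smooth media agree outside $\Omega$ and $\mathcal F=\tilde{\mathcal F}$, then $\lambda=\tilde\lambda$, $\mu=\tilde\mu$ and $\rho=\tilde\rho$.
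\end{theorem}

Trapped rays, total internal reflection, nonconvex interfaces, edges and junctions are all allowed. Theorem \ref{t:main} below localizes the result in space and time, and Theorem \ref{t:freq} treats a single frequency. To our knowledge, those two theorems are new even for smooth media.

The proof uses a \emph{mixed kernel} $G(x,y)$, which solves the stationary equation of one medium in $x$ and that of the other in $y$. The scheme of continuing such a kernel toward the diagonal, estimating it on shrinking spheres by spherical harmonics, and using its flux to transfer solutions is due to OpenAI \cite{OApatch}, for the scalar anisotropic Calder\'on problem; see also Chen, Jiang, Liu and Tao \cite{CJLT}. In \cite{OApatch} the continuation is coupled to a bootstrap on the difference of the two metrics. Here we prove a continuation theorem, with polynomial growth at the diagonal, for any two systems whose principal part is the Euclidean Laplacian. It makes the transfer a differential operator, and we show that for Lam\'e systems this operator is the identity. The last step has analogues in \cite{DD,DDDZ}, which also use transport along null directions and a system of finite type. We build the kernel from short-time data with the isometry of the boundary control method \cite{Bel,BL}. No result of the preprints just cited is used in our proofs. Apart from standard linear theory, the only input is the unique continuation theorem of \cite{EINT}.

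\section{The measurements}

\subsection{Media and paths}

\begin{definition}
A \emph{medium} is a triple of real functions $\lambda,\mu,\rho\in L^\infty(\RR^3)$ such that $\mu$, $3\lambda+2\mu$ and $\rho$ have a positive lower bound. It is \emph{piecewise smooth} if there are a closed set $Z$ of zero two-dimensional Hausdorff measure and a relatively closed, smooth, embedded surface $\Gamma\subset\RR^3\setminus Z$ with the following properties. The parameters are $C^\infty$ off $\Gamma\cup Z$, and near each point of $\Gamma$ they are $C^\infty$ up to $\Gamma$ from either side.
\end{definition}

The set $Z$ contains the edges and corners, and nothing is assumed there. The case $Z=\emptyset$ is that of \cite{CHKU}. Media that agree almost everywhere are identified.

A polygonal path is \emph{admissible} if it avoids $Z$, is transversal to $\Gamma$, and has no vertex or endpoint on $\Gamma$. It then meets $\Gamma$ finitely often. Almost every translate of a given polygonal path is admissible, by Sard's theorem and because plane projections of $Z$ have zero area. The \emph{length} of a path will mean $\int c_S^{-1}|dx|$. For $V$ open and $x\notin\Gamma\cup Z$, let $d_S(x,V)$ be the infimum of the lengths of admissible paths from $V$ to $x$. It is at most $\operatorname{dist}(x,V)/\inf c_S$.

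\subsection{Elastic waves}

The operator $\mathsf A=-\rho^{-1}L$, defined by its quadratic form on $H^1$, is self-adjoint and nonnegative in $L^2(\RR^3,\rho\,dx)$. This weak formulation contains the transmission conditions. Put $\mathcal C_t=\cos(t\sqrt{\mathsf A})$. For $V$ open, define
\[
\mathcal F_{V,2T}:(h_0,h_1)\mapsto u|_{(0,2T)\times V},\qquad h_0,h_1\in C_c^\infty(V),
\]
where $Qu=0$ and $(u,\p_tu)|_{t=0}=(h_0,h_1)$. For a source $F$ vanishing near $t=0$, we write $Q^{-1}F$ for the solution with zero Cauchy data. On bounded time intervals, $Q^{-1}$ is continuous from $C^{k+1}_tH^{-1}$ to $C^k_tH^1$.

\begin{theorem}[Eller, Isakov, Nakamura and Tataru \cite{EINT}]\label{t:uc}
Suppose that the parameters are smooth near $x_0$. Let $\Phi$ be smooth and real, with $\Phi(t_0,x_0)=0$ and $|\p_t\Phi|<c_S|\nabla_x\Phi|$ at $(t_0,x_0)$. A smooth solution of $Qu=0$ near $(t_0,x_0)$ that vanishes where $\Phi<0$ vanishes near $(t_0,x_0)$.
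\end{theorem}

\begin{lemma}\label{l:path}
Let $\mathcal O$ be open, and let an admissible path in $\mathcal O$ of length $l$ join an open set $V\subset\mathcal O$ to $x$. If $Qu=0$ weakly in $(-\tau,\tau)\times\mathcal O$ and $u=0$ on $(-\tau,\tau)\times V$, then $u=0$ near $(t,x)$ for $|t|<\tau-l$.
\end{lemma}

\begin{proof}
After mollifying in $t$, we may assume that $u$ is smooth in $t$ with values in $H^1_{\rm loc}$, hence smooth wherever the parameters are. Suppose that $u=0$ near $[-s,s]\times\{x_1\}$, and that the parameters are smooth with $c_S>c$ near $\overline B(x_1,R)\subset\mathcal O$. Apply Theorem \ref{t:uc} to the surfaces $|x-x_1|=\kappa f(t)$, $0<\kappa\le1$, where $f$ is smooth, $0\le f\le R$, $f(\pm s)=0$ and $|f'|\le c$. This shows that $u=0$ near $(t,x_2)$ if $x_2\in B(x_1,R)$ and $|t|<s-|x_2-x_1|/c$. Fine subdivision proves the lemma for paths that miss $\Gamma$.

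At a crossing point, we first spread the vanishing over the incoming side of a small neighborhood. In that neighborhood $u$ then also solves the system whose parameters are extended smoothly from the other side. So we can cross, with an arbitrarily small loss of time.
\end{proof}

\section{Unique recovery of piecewise smooth parameters}

Our main theorem is the following. Taking $V=\RR^3\setminus\overline\Omega$ and $T$ large gives Theorem \ref{t:intro}.

\begin{theorem}\label{t:main}
Let two piecewise smooth media agree on a nonempty open set $V$, and let $T>0$. If $\mathcal F_{V,2T}=\tilde{\mathcal F}_{V,2T}$, then $(\lambda,\mu,\rho)=(\tilde\lambda,\tilde\mu,\tilde\rho)$ on $\{x:d_S(x,V)<T\}$.
\end{theorem}

\begin{rem}
The distance refers to only one of the media, and no relation between $\Gamma$ and $\tilde\Gamma$ is assumed. Some normalization on $V$ is necessary, since multiplying $\lambda,\mu,\rho$ by a common constant leaves the waves unchanged.
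\end{rem}

For the stationary version, let $\Omega$ be bounded and connected with smooth boundary, let $\Sigma_0\subset\p\Omega$ be open and nonempty, and fix $\omega\ge0$. The \emph{local Cauchy data} are the pairs of displacement and traction on $\Sigma_0$ of the solutions $u\in H^1(\Omega)$ of $Lu+\omega^2\rho u=0$ whose trace is supported in $\Sigma_0$.

\begin{theorem}\label{t:freq}
If two piecewise smooth media are smooth near $\Sigma_0$ and have the same local Cauchy data, then $\lambda=\tilde\lambda$, $\mu=\tilde\mu$ and $\omega^2\rho=\omega^2\tilde\rho$ in $\Omega$.
\end{theorem}

\section{Mixed kernels}

In this section $N$ is an open ball centered at $x_0$, $B\Subset N$ is an open ball with $x_0\in\p B$, and
\[
\mathcal X=(B\times N)\cup(N\times B).
\]
All coefficients are smooth in $N$, and dot products are bilinear.

\subsection{Continuation up to the diagonal}

A \emph{Laplace system} is an operator $\Delta+\sum_j a_j(x)\p_j+a_0(x)$ with complex $m\times m$ coefficients. Its solutions have the classical unique continuation property from open sets. Let $P_1,P_2$ be two such systems. On functions $G(x,y)\in\CC^m\otimes\CC^m$, we let $P_1$ act on $x$ and the first index, and $P_2$ on $y$ and the second index, so that they commute. A \emph{joint solution} satisfies $P_1G=P_2G=0$. It is smooth and obeys interior estimates, because $P_1+P_2$ is elliptic.

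The next proposition is the analytic core of the paper. We prove it in Appendix \ref{a:cont}.

\begin{prop}\label{p:cont}
Let $G\in\mathcal D'(\mathcal X)$ be a joint solution off the diagonal. Then there is a ball $N'$ centered at $x_0$ such that $G$ extends as a joint solution to $\{(x,y)\in N'\times N':x\ne y\}$, with $|G(x,y)|\le C|x-y|^{-C}$ there.
\end{prop}

\subsection{The four-component system}

Let $\E=q-L$, where $q$ is a smooth complex function. This operator equals its transpose. Put $Ju=(u,d)$ with $d=\dv u$. If $\E u=0$, then
\begin{align*}
\mu\Delta u&=-(\lambda+\mu)\nabla d-d\nabla\lambda-2(\sg u)\nabla\mu+qu,\\
(\lambda+2\mu)\Delta d&=-2\nabla\mu\cdot\Delta u-2\nabla(\lambda+\mu)\cdot\nabla d-d\Delta\lambda-2\nabla^2\mu:\nabla u+\nabla q\cdot u+qd .
\end{align*}
Inserting the first equation into the second gives the familiar reduction $\mathbf PJu=0$, with $\mathbf P$ a $4\times4$ Laplace system.

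Symbols will be formed by replacing $\p$ with $\zeta\in\CC^3$. Call $\zeta$ \emph{null} if $\zeta\neq0$ and $\zeta\cdot\zeta=0$, and then put
\[
E_\zeta=\{(a,b)\in\CC^3\times\CC:\zeta\cdot a=0\}.
\]
Let $\mathbf p(x,\zeta)$ be the symbol of the first-order part of $\mathbf P$. The first three components of $\mathbf p(x,\zeta)(a,b)$ form a linear combination of $a$ and $\zeta$. Hence
\begin{equation}\label{e:inv}
\mathbf p(x,\zeta)E_\zeta\subset E_\zeta .
\end{equation}

\begin{lemma}\label{l:jets}
Take any point of $N$ as the origin, and let $k\ge0$.
\begin{enumerate}
\item[(a)] The $k$-jets at $0$ of local solutions of $\E u=0$ are exactly those with $\p^\alpha\E u(0)=0$ for $|\alpha|\le k-2$. As the point varies, they form a smooth vector bundle.
\item[(b)] If $\zeta$ is null and $e\in E_\zeta$, some local solution satisfies $Ju=(\zeta\cdot x)^ke+O(|x|^{k+1})$.
\end{enumerate}
\end{lemma}

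\begin{proof}
(a) Let $L_0$ be $L$ with its parameters frozen at $0$. Since $L_0$ divides $\Delta^2I$, it maps homogeneous polynomials of degree $j$ onto those of degree $j-2$. So the listed conditions are independent. They define a smooth bundle whose rank is the dimension of $\{p:L_0p=0,\ \deg p\le k\}$. For each such $p$, dilate a small ball to the unit ball and solve the dilated equation with Dirichlet data $p$. The solution tends to $p$ in $C^k$ as the radius tends to zero. Thus the jets of solutions span a space of the same dimension.

(b) Write $e=(a,b)$. As $L_0$ kills $a(\zeta\cdot x)^k$, this polynomial is the $k$-jet of a solution $u$. It is divergence free, so $Ju=O(|x|^k)$. Then $\mathbf PJu=0$ shows that the degree $k$ part of $\dv u$ is harmonic. It suffices to change that part by an arbitrary harmonic $H$, homogeneous of degree $k$. For $v=\alpha xH+\beta|x|^2\nabla H$ we have
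\[
\dv v=\big((k+3)\alpha+2k\beta\big)H,\qquad \Delta v=\big(2\alpha+(4k+2)\beta\big)\nabla H .
\]
The determinant is $4k^2+10k+6\neq0$, so we can arrange $\dv v=H$ and $L_0v=0$. Add to $u$ a solution with $(k+1)$-jet $v$.
\end{proof}

\begin{lemma}\label{l:symb}
Let $D$ be a differential operator of order at most $k$ acting on $\CC^4$-valued functions in an open subset of $N$, and let $\sigma$ be its symbol of order $k$.
\begin{enumerate}
\item[(a)] If $DJu=0$ for all local solutions $u$, then $\sigma(x,\zeta)$ vanishes on $E_\zeta$ for all null $\zeta$.
\item[(b)] If $k\ge1$ and $\sigma$ vanishes in this way, then $D$ agrees on all such $Ju$ with an operator of order at most $k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{l:jets}(b). For (b), let $(p,p_4)$ be a row of $\sigma$. Both $p_4$ and $p\times\zeta$ vanish on the null cone, so they are divisible by $\zeta\cdot\zeta$. Write $p\times\zeta=(\zeta\cdot\zeta)w$. Then $w\cdot\zeta=0$. Exactness of the Koszul complex gives a polynomial $p'$ with $w=p'\times\zeta$, and then a polynomial $f$ with $p=(\zeta\cdot\zeta)p'+f\zeta$. Thus
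\[
(p,p_4)=(\zeta\cdot\zeta)\sigma'+f\,(\zeta,0).
\]
We can take $\sigma',f$ homogeneous and depending linearly on $(p,p_4)$, hence smooth in $x$. Subtract $\sigma'(x,\p)\mathbf P(u,d)+f(x,\p)(\dv u-d)$ from this row of $D(u,d)$.
\end{proof}

\subsection{Local uniqueness}

\begin{prop}\label{p:local}
Let $\E=q-L$ and $\tilde\E=\tilde q-\tilde L$ agree on $B$. Suppose that $G\in\mathcal D'(\mathcal X;\CC^{3\times3})$ satisfies
\begin{equation}\label{e:mixed}
\tilde\E_xG=\E_yG=\delta(x-y)I\quad\text{on }\mathcal X .
\end{equation}
Then $(\lambda,\mu,q)=(\tilde\lambda,\tilde\mu,\tilde q)$ near $x_0$.
\end{prop}

\begin{proof}
\textbf{The transfer is a differential operator.}
Apply Proposition \ref{p:cont} to $J_xJ_yG$, with $P_1=\tilde{\mathbf P}$ and $P_2=\mathbf P$. The upper left $3\times3$ block of the extension continues $G$. If we apply $\tilde\E_x$ to the first three rows of the extension, we get a solution of $P_2$ in $y\in N'\setminus\{x\}$ that vanishes for $y\in B$. So $\tilde\E_xG=0$ off the diagonal of $N'\times N'$. In the same way $\E_yG=0$ there.

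For a solution of $\E u=0$ near $x\in N'$, set
\[
\mathcal Tu(x)=\int G(x,y)\,\E(\chi u)(y)\,dy,
\]
where $\chi$ has small support and equals $1$ near $x$. Integration by parts shows that the choice of $\chi$ does not matter. Hence $\tilde\E\mathcal Tu=0$. By \eqref{e:mixed}, $\mathcal Tu=u$ at points of $B$. Shrinking $\chi$ gives
\[
|\mathcal Tu(x)|\le Cr^{-C}\|u\|_{C^1(B(x,r))}\qquad\text{for small } r .
\]
So $\mathcal Tu(x)$ depends only on a jet of $u$ at $x$, of a fixed order. By Lemma \ref{l:jets}(a), the jets of finitely many solutions $u_j$ give a local frame of the bundle of such jets. Each $\mathcal Tu_j$ is smooth. Therefore $\mathcal T$ is given on solutions by a differential operator with smooth coefficients in $N'$.

\medskip\noindent\textbf{The transfer is a scalar multiplier.}
Choose a $4\times4$ differential operator $\mathbf T$ on $N'$, of least order $k$, with $\mathbf TJu=J\mathcal Tu$ for all local solutions. Let $\sigma$ be its principal symbol. The operator $\tilde{\mathbf P}\mathbf T-\mathbf T\mathbf P$ has order at most $k+1$ and kills every $Ju$. By Lemma \ref{l:symb}(a),
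\[
2\zeta\cdot\nabla_x\sigma+\tilde{\mathbf p}\sigma-\sigma\mathbf p=0\quad\text{on }E_\zeta .
\]
By \eqref{e:inv}, this is a closed Cauchy--Riemann system for $\sigma|_{E_\zeta}$ on each plane parallel to $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$. Applying $\bar\zeta\cdot\nabla$ turns it into a two-dimensional Laplace system, so it has unique continuation.

Suppose that $k\ge1$. Lemma \ref{l:symb}(a), applied to $\mathbf T-I$, gives $\sigma|_{E_\zeta}=0$ in $B\cap N'$. Hence $\sigma(x,\zeta)|_{E_\zeta}=0$ whenever the plane through $x$ meets $B\cap N'$. For fixed $x$, this holds for a nonempty open set of null $\zeta$. The expressions $\sigma(x,\zeta)(\zeta\times v,b)$ are polynomial in $\zeta$ and the null cone is irreducible, so it holds for all null $\zeta$. Lemma \ref{l:symb}(b) now contradicts the minimality of $k$.

Thus $\mathcal Tu=\alpha u+\alpha'\dv u$, with a matrix $\alpha(x)$ and a vector $\alpha'(x)$, and $\dv\mathcal Tu$ has order zero in $Ju$. Lemma \ref{l:symb}(a) gives $\zeta\cdot(\alpha a+\alpha'b)=0$ on $E_\zeta$. So $\alpha'=0$, and every null vector is an eigenvector of $\alpha^T$. The null cone is not contained in finitely many planes, so $\alpha$ is scalar. It equals $1$ on $B\cap N'$.

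\medskip\noindent\textbf{The multiplier is one.}
Shrink $N'$ so that $\alpha\ne0$. By Lemma \ref{l:jets}(a) with $k=2$, we have the operator identity $\alpha\tilde\E\alpha=\nu\E$ for a smooth matrix $\nu(x)$. The principal symbol of $L$ is $\ell(\xi)=\mu(\xi\cdot\xi)I+(\lambda+\mu)\xi\xi^T$. Comparing principal symbols shows that every real $\xi\ne0$ is an eigenvector of $\nu$, so $\nu$ is scalar. Transposition gives $[\E,\nu]=0$. A second commutator gives $\ell(\nabla\nu)=0$, and so $\nabla\nu=0$, since $\mu,\lambda+\mu>0$. Hence $\nu=1$, and
\[
\tilde\E=\beta\E\beta,\qquad \beta=1/\alpha .
\]
Apply this to constant vectors $c$. We find that $c\mapsto L(\beta c)$ is a scalar matrix at each point. Now $L(\beta c)$ equals $\mu(\Delta\beta)c+(\lambda+\mu)(\nabla^2\beta)c$ plus terms linear in $\nabla\beta$. Therefore
\[
\p_i\p_j\beta=f\delta_{ij}+\sum_l a_{ij}^l\p_l\beta
\]
with smooth $f$ and $a^l_{ij}$. For $i\ne j$, the identity $\p_j(\p_i^2\beta)=\p_i(\p_i\p_j\beta)$ then expresses $\p_jf$ linearly in $(f,\nabla\beta)$. So $(f,\nabla\beta)$ solves a homogeneous linear ODE along every line. It vanishes on $B\cap N'$, hence on $N'$. Thus $\beta=1$ and $\tilde\E=\E$.
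\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:freq}}

\subsubsection*{Summary of the proof}
We follow a path from $V$ to the first point near which the media differ. Unique continuation carries the measurements up to that point, with some time to spare. If the point is not on an interface, the remaining time suffices to construct a mixed kernel, and Proposition \ref{p:local} gives a contradiction. At an interface we first recover the jets of the parameters on the far side. We then alter both media on the known side so that the interface disappears locally.

\begin{definition}
Two media are \emph{matched} on an open set $U$ for time $T>0$ if they agree on $U$ and $\mathcal C_tf=\tilde{\mathcal C}_tf$ on $U$ for all $f\in L^2(U)$ and $|t|<2T$.
\end{definition}

By Duhamel's formula, it is equivalent to ask that the media agree on $U$ and that $Q^{-1}F=\tilde Q^{-1}F$ on $(0,2T)\times U$ for all $F\in C_c^\infty((0,2T)\times U)$. The media in Theorem \ref{t:main} are matched on $V$ for time $T$.

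\begin{lemma}\label{l:move}
Let two piecewise smooth media agree on an open set $\mathcal O$ and be matched on $V\subset\mathcal O$ for time $T$. Let $l<T$, and suppose that each point of an open set $U$ is joined to $V$ by an admissible path in $\mathcal O$ of length less than $l$. Then the media are matched on $U$ for time $T-l$.
\end{lemma}

\begin{proof}
The wave $(\mathcal C_t-\tilde{\mathcal C}_t)f$ solves the common system in $\mathcal O$. If $f\in L^2(V)$, it vanishes on $U$ for $|t|<2T-l$, by Lemma \ref{l:path}. By self-adjointness, the wave with $f\in L^2(U)$ vanishes on $V$ for the same times. Apply Lemma \ref{l:path} again.
\end{proof}

\begin{lemma}\label{l:smooth}
Let two media be smooth near $x_0$ and matched, for some time $T$, on a ball $B$ with $x_0\in\p B$. Then they agree near $x_0$.
\end{lemma}

\begin{proof}
Put $a=T/3$. Choose a ball $N$ about $x_0$, of diameter less than $a\inf c_S$, on which both media are smooth. Shrink $B$ toward $x_0$ so that $B\Subset N$. Let $\mathcal H_s$ be the closed span of $\{\mathcal C_tf:|t|\le s,\ f\in L^2(B)\}$. If $v\perp\mathcal H_a$, then $\mathcal C_tv=0$ on $(-a,a)\times B$, so $v=0$ on $N$ by Lemma \ref{l:path}. Hence $L^2(N)\subset\mathcal H_a$.

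Since $2\mathcal C_t\mathcal C_s=\mathcal C_{t+s}+\mathcal C_{t-s}$, the rule $W\mathcal C_tf=\tilde{\mathcal C}_tf$ defines an isometry of $\mathcal H_{2a}$ into $L^2(\tilde\rho\,dx)$. Extend $W$ by zero on $\mathcal H_{2a}^\perp$. We have $Wf=f$ for $f\in L^2(B)$. Taking inner products with such $f$ gives $Wv=v$ on $B$ for every $v$. So the kernel of $W$ is $\delta(x-y)I$ on $\mathcal X$.

Moreover $W\mathcal C_tv=\tilde{\mathcal C}_tWv$ for $v\in\mathcal H_a$ and $|t|\le a$. If $v\in C_c^\infty(N)$, then $2t^{-2}(v-\mathcal C_tv)\to\mathsf Av$ as $t\to0$. By the spectral theorem, $Wv$ is in the domain of $\tilde{\mathsf A}$, and $\tilde{\mathsf A}Wv=W\mathsf Av$.

Let $R=(\mathsf A+1)^{-1}$, and let $\chi\in C_c^\infty(N)$ equal $1$ on a ball $N_1$ about $x_0$ with $B\Subset N_1$. Define
\[
\mathcal G=\tilde R\chi W+(1-\chi)WR+\tilde R[\tilde{\mathsf A},\chi]WR .
\]
This is bounded on $L^2$, because $[\tilde{\mathsf A},\chi]$ has order one and coefficients in $C_c^\infty(N)$. For $v\in C_c^\infty(N)$, we have $(\tilde{\mathsf A}+1)\mathcal Gv=Wv$ in $N_1$, and
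\[
\mathcal G(\mathsf A+1)v=\tilde R(\tilde{\mathsf A}+1)(\chi Wv)+(1-\chi)Wv=Wv .
\]
So the kernel of $v\mapsto\mathcal G(v/\rho)$ satisfies \eqref{e:mixed}, with $N_1$ in place of $N$, $q=\rho$ and $\tilde q=\tilde\rho$. Apply Proposition \ref{p:local}.
\end{proof}

In the next two lemmas, a smooth graph $\Sigma$ divides a neighborhood $N$ of $x_0\in\Sigma$ into two sides $N_\pm$. The media are matched on $N_-$ for some time $T$, and both are smooth in $N_+$ up to $\Sigma$. Call $F\in C^\infty([0,2T];H^{-1})$ an \emph{outer source} if it vanishes near $t=0$ and is spatially supported in a compact subset of $N_-\cup\Sigma$. By translation and mollification, it is a limit of smooth sources supported in $N_-$. Hence
\begin{equation}\label{e:outer}
Q^{-1}F=\tilde Q^{-1}F\quad\text{on }(0,2T)\times N_-
\end{equation}
for outer sources. For the same reason, $F(t)$ annihilates every $H^1$ function that vanishes on $N_-$.

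\begin{lemma}\label{l:bdy}
The functions $\lambda-\tilde\lambda$, $\mu-\tilde\mu$ and $\rho-\tilde\rho$ on $N_+$ vanish to infinite order at $\Sigma$.
\end{lemma}

This is a boundary layer computation, which we give in Appendix \ref{a:jets}.

\begin{lemma}\label{l:interface}
The two media agree near $x_0$.
\end{lemma}

\begin{proof}
Extend the first medium smoothly from $N_+$ to a ball $N_1\Subset N$ about $x_0$, small enough to preserve positivity. On $N_1\cap N_-$, replace both media by this extension. By Lemma \ref{l:bdy}, the new operators $Q',\tilde Q'$ have smooth coefficients in $N_1$. Also $Q-Q'=\tilde Q-\tilde Q'$, and this operator involves only values on $N_-$.

Let $F\in C_c^\infty((0,2T)\times N_-)$ and $u=Q'^{-1}F$. Then $Qu=F+(Q-Q')u$ is an outer source. By \eqref{e:outer}, $\tilde u=\tilde Q^{-1}Qu$ equals $u$ on $N_-$. Therefore $\tilde Q'\tilde u=Qu-(Q-Q')u=F$. So the new media are matched on $N_-$, and by Lemma \ref{l:smooth} they agree near $x_0$. On $N_+$ they are the original media.
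\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal O$ be the largest open set on which the media agree. It suffices to show that $x\in\mathcal O$ when $d_S(x,V)<T$ and $x\notin\Gamma\cup Z\cup\tilde\Gamma\cup\tilde Z$. Choose a path $\gamma$ from $V$ to $x$, of length $l<T$, that is admissible for both media. This is possible after a small translation and the addition of a short final segment.

By another such adjustment, we may assume that $\Gamma\cup\tilde\Gamma$ is a single smooth surface near each crossing point. Indeed, near a crossing in $\Gamma\cap\tilde\Gamma$, the two surfaces are graphs of functions $f,\tilde f$ on the plane normal to $\gamma$. We need only avoid the boundary of $\{f=\tilde f\}$, which is closed and nowhere dense.

Suppose that $\gamma$ has a first point $x_0$ outside $\mathcal O$, and put $T'=(T-l)/2$.

\medskip\noindent\textbf{Smooth case:} $x_0\notin\Gamma\cup\tilde\Gamma$. Take a slightly earlier point $x_1$ of $\gamma$ and a radius $R$ with $|x_1-x_0|<R<T'\inf c_S$, such that both media are smooth near $\overline B(x_1,R)$. By Lemma \ref{l:move}, they are matched near $x_1$ for time $T'$. Let $r\le R$ be maximal with $B(x_1,r)\subset\mathcal O$. By the same lemma, the media are matched on $B(x_1,r)$ for a positive time. Lemma \ref{l:smooth} gives $\p B(x_1,r)\subset\mathcal O$. So $r=R$ and $x_0\in\mathcal O$, a contradiction.

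\medskip\noindent\textbf{Interface case:} $x_0\in\Gamma\cup\tilde\Gamma$. Choose $N$ so small that any two points of the incoming side $N_-$ are joined in $N_-$ by a polygonal path of length less than $T'$. The smooth case applies to paths that follow $\gamma$ into $N_-$ and then stay there. Hence $N_-\subset\mathcal O$. By Lemma \ref{l:move}, the media are matched on $N_-$ for time $T'$. Lemma \ref{l:interface} gives $x_0\in\mathcal O$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:freq}]
Push $\p\Omega$ outward over a small disc compactly contained in $\Sigma_0$, obtaining a smooth domain $\Omega'$. On $V=\Omega'\setminus\overline\Omega$, give both media the values $\lambda=\mu=1$ and $q=i$. In $\Omega$, put $q=-\omega^2\rho$ and $\tilde q=-\omega^2\tilde\rho$. Solutions of $\E u=0$ have unique continuation along admissible paths: use $\mathbf PJu=0$, and cross interfaces as in Lemma \ref{l:path}.

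The operator $\E:H^1_0(\Omega')\to H^{-1}(\Omega')$ is Fredholm of index zero. If $\E u=0$, then $\int(\operatorname{Im}q)|u|^2=0$. So $u$ vanishes on $V$, hence everywhere. Thus $\E$ is invertible, and so is $\tilde\E$.

Now call the media matched on $U$ if $(\lambda,\mu,q)=(\tilde\lambda,\tilde\mu,\tilde q)$ on $U$ and $\E^{-1}F=\tilde\E^{-1}F$ on $U$ for $F\in C_c^\infty(U)$. They are matched on $V$. Indeed, replacing $\E^{-1}F$ in $\Omega$ by the solution of $\tilde\E$ with the same local Cauchy data produces $\tilde\E^{-1}F$.

The four lemmas carry over. Lemma \ref{l:move} holds with no restriction on length, because the inverses equal their transposes. For Lemma \ref{l:smooth}, let $G$ be the kernel of $\E^{-1}$ for $x\in B$ and that of $\tilde\E^{-1}$ for $y\in B$. These agree on $B\times B$ and give \eqref{e:mixed}. In Lemmas \ref{l:bdy} and \ref{l:interface}, omit $t$ and replace $\rho\p_t^2$ by $q$. The altered operators of Lemma \ref{l:interface} are still invertible: they are piecewise smooth, and we can keep $\operatorname{Im}q$ nonnegative everywhere and positive on an open set. The proof of Theorem \ref{t:main}, with paths in $\Omega'$, now gives the result.
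\end{proof}

\section{Discussion}

By finite speed of propagation, $\mathcal F_{V,2T}$ carries no information about points at $P$ travel time greater than $T$ from $V$. Theorem \ref{t:main} recovers the medium at $S$ travel time less than $T$. We do not know whether the region in between is determined. This question concerns only the least observation time and does not affect Theorem \ref{t:intro}.

Our proof uses the exact data, and it gives neither a stability estimate nor a reconstruction formula. When a convex foliation exists, the methods of \cite{CHKU,SUV2,BHKU} have the advantage of working with high frequencies alone.

\appendix

\section{Proof of Lemma \ref{l:bdy}}\label{a:jets}

We use oscillating boundary layers, a standard tool in boundary determination; compare \cite{LN,DDDZ}. Put an arbitrary point of $\Sigma$ at the origin, with $N_+$ given locally by $n:=x_3-f(x')>0$, where $f(0)=0$ and $\nabla f(0)=0$. Set $y'=x'/\sqrt h$ and $y_3=n/h$. In $N_+$ we seek
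\[
u=e^{ix_1/h}\sum_{j\le j_0}h^{j/2}v_j(t,y).
\]
Here $v_j$ belongs to the space $\mathcal V$ of finite sums of terms $y_3^le^{-y_3}\chi_l(t,y')$, with $\chi_l\in C_c^\infty((0,2T)\times\RR^2;\CC^3)$.

Taylor expansion gives $h^2e^{-ix_1/h}Qe^{ix_1/h}\sim\sum h^{j/2}Q_j$, where the $Q_j$ have polynomial coefficients and preserve $\mathcal V$. The leading term is $Q_0=-L_0(i,0,\p_{y_3})$, with parameters frozen at $0$ from $N_+$. Its determinant is a nonzero polynomial in $\p_{y_3}$, so it maps $\mathcal V$ onto itself. Start from $v_0=\chi(t,y')\mathbf v(y_3)$, where $Q_0\mathbf v=0$ and $\chi\ne0$ is real, and solve successively for the $v_j$. Cut off in $n$, and extend evenly in $n$. Given $K$, taking $j_0$ large yields $u$, bounded in each $C^k_tH^1$, with
\[
Qu=F+O(h^K)\quad\text{in each }C_t^kL^2,
\]
where $F$ is an outer source. Construct $\tilde u,\tilde F$ for $\tilde Q$ in the same way, with phase $e^{-ix_1/h}$ and leading term $\chi\overline{\tilde{\mathbf v}}$, where $\tilde Q_0\tilde{\mathbf v}=0$.

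In the bilinear space-time pairing, \eqref{e:outer} gives, modulo $O(h^K)$,
\[
\langle Qu,\tilde u\rangle\equiv\langle\tilde Q^{-1}F,\tilde Q\tilde u\rangle\equiv\langle\tilde Q^{-1}F,\tilde F\rangle=\langle Q^{-1}F,\tilde F\rangle\equiv\langle u,\tilde Q\tilde u\rangle .
\]
That is,
\begin{equation}\label{e:aless}
\int_0^{2T}\!\!\int_{N_+}(\lambda-\tilde\lambda)\dv u\,\dv\tilde u+2(\mu-\tilde\mu)\sg u:\sg\tilde u-(\rho-\tilde\rho)\p_tu\cdot\p_t\tilde u=O(h^K).
\end{equation}

Assume inductively that $\lambda-\tilde\lambda=n^ma$ and $\mu-\tilde\mu=n^mb$, and also $\rho-\tilde\rho=n^{m-2}c$ if $m\ge2$, with $a,b,c$ smooth up to $\Sigma$. This is trivial for $m=0$. Put $w=e^{iy_1}\mathbf v$ and $\tilde w=e^{iy_1}\tilde{\mathbf v}$. Take $K>m$, divide \eqref{e:aless} by $h^m$, and let $h\to0$:
\[
\|\chi\|^2\int_0^\infty y_3^m\Big(a(0)\dv w\,\overline{\dv\tilde w}+2b(0)\sg w:\overline{\sg\tilde w}\Big)dy_3
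=\|\p_t\chi\|^2c(0)\int_0^\infty y_3^{m-2}\,w\cdot\overline{\tilde w}\,dy_3 .
\]
The right side is to be read as $0$ if $m<2$.

Let $\zeta=(i,0,-1)$. The fields $\zeta e^{\zeta\cdot y}$ and $e_2e^{\zeta\cdot y}$ are harmonic and divergence free, so either can serve as both $w$ and $\tilde w$. The ratio $|\sg w|^2/|w|^2$ is $2$ for the first and $1$ for the second. Hence $b(0)=0$, and $c(0)=0$ if $m\geq 2$. Finally take
\[
w=\Big(y_3\zeta-\frac{\lambda+3\mu}{\lambda+\mu}e_3\Big)e^{\zeta\cdot y},\qquad \dv w=\frac{2\mu}{\lambda+\mu}e^{\zeta\cdot y},
\]
with frozen parameters, and the corresponding $\tilde w$. This gives $a(0)=0$. The point of $\Sigma$ was arbitrary, so the inductive assumption holds for $m+1$. \qed

\section{Proof of Proposition \ref{p:cont}}\label{a:cont}

We first prove a quantitative extension lemma of Hartogs type. With it we continue $G$ to the outside of a thin tube about the diagonal, and then shrink the tube. The resulting bound is slightly worse than polynomial, and a last argument improves it.

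\subsection{Extension across a product}

A M\"obius change of variables takes a Laplace system to a Laplace system, up to a positive scalar factor. A \emph{weight} on a bounded open set $X$ is a nonconstant real affine function composed with a M\"obius map that is finite on $\overline X$. These are among the limiting Carleman weights of \cite{KSU}. If $\phi$ is a weight and $P$ is a Laplace system near $\overline X$, then
\begin{equation}\label{e:carl}
\|e^{\tau\phi}v\|_{L^2}\le C\|e^{\tau\phi}Pv\|_{L^2},\qquad v\in C_c^\infty(X),\quad\tau\ge\tau_0 .
\end{equation}
To see this, we may assume that $\phi$ is affine. Put $\Phi=\tau\phi+\nu|x|^2/2$ and $w=e^\Phi v$. The commutator of the symmetric and antisymmetric parts of $e^\Phi\Delta e^{-\Phi}$ gives
\[
\|e^\Phi\Delta v\|^2\ge4\nu\int|\nabla w|^2+|\nabla\Phi|^2|w|^2 .
\]
The lower-order terms are absorbed by fixing $\nu$ large and then taking $\tau$ large. The constants are uniform for bounded coefficients and compact families of the affine and M\"obius maps.

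\begin{lemma}\label{l:prod}
Let $\phi,\psi$ be weights on $X,Y$, let $X_0\subset X$ and $Y_0\subset Y$ be compact, and put
\[
\mathcal U_\eps=\{(x,y)\in X\times Y:\phi(x)+\psi(y)>\eps\}.
\]
A joint solution on $\mathcal U_0\setminus(X_0\times Y_0)$ with $|G|\le K$ extends to a joint solution on $\mathcal U_0$, with $|G|\le CK\eps^{-C}$ on $\mathcal U_\eps$ for $0<\eps<1$. For fixed sets, $C$ is uniform for compact families of weights and for coefficients bounded in $C^\infty$.
\end{lemma}

\begin{proof}
Take $\chi_1\in C_c^\infty(X)$ and $\chi_2\in C_c^\infty(Y)$ equal to $1$ near $X_0$ and $Y_0$. Let $\eta$ be a fixed smooth function of $(\phi+\psi)/\eps$, equal to $0$ off $\mathcal U_\eps$ and to $1$ on $\mathcal U_{2\eps}$. By \eqref{e:carl}, $P_1$ on $C_c^\infty(X)$ has a left inverse $R_\tau$ of norm at most $C$ on $L^2(X,e^{2\tau\phi}dx)$. Acting in $x$ and the first index, it commutes with $P_2$. Define
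\[
F_\tau=R_\tau\big(\eta[P_1,\chi_1]G\big).
\]
Write $\|v\|_\tau=\|e^{\tau(\phi+\psi)}v\|_{L^2}$, and let $K_\eps$ denote any bound of the form $CK\eps^{-C}$. We have
\begin{equation}\label{e:two}
P_2F_\tau=R_\tau[P_2,\eta][P_1,\chi_1]G,\qquad
F_\tau-\eta\chi_1G=-R_\tau[P_1,\eta]\chi_1G\quad\text{for }y\notin Y_0 .
\end{equation}
The derivatives of $\eta$ are supported where $\eps\le\phi+\psi\le2\eps$. By interior estimates for $G$, the first expression in \eqref{e:two} has $\|\cdot\|_\tau$ norm at most $K_\eps e^{2\tau\eps}$ when $y$ is restricted to a compact subset of $Y$. The same holds for the second expression and its $y$-gradient on compact subsets of $Y\setminus Y_0$.

The norms $\|\cdot\|_\tau$ and $\|\cdot\|_{\tau+1}$ are uniformly equivalent, and $\eta\chi_1G$ cancels in $F_{\tau+1}-F_\tau$. So \eqref{e:carl} in the variable $y$ gives
\[
\|\chi_2(F_{\tau+1}-F_\tau)\|_\tau\le C\big\|P_2\big(\chi_2(F_{\tau+1}-F_\tau)\big)\big\|_\tau\le K_\eps e^{2\tau\eps}.
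\]
The $L^2(\mathcal U_{3\eps})$ norm of $\chi_2(F_{\tau+1}-F_\tau)$ is thus at most $K_\eps e^{-\tau\eps}$. Together with \eqref{e:two}, this shows that $F_{\tau_0+j}$ converges in $L^2_{\rm loc}(\mathcal U_{3\eps})$. The limit $F$ satisfies $\|\chi_2F\|_{L^2}\le K_\eps$ and $P_2F=0$, and $F=\chi_1G$ for $y\notin Y_0$.

Put $\hat G=F+(1-\chi_1)G$. Then $P_2\hat G=0$, and $\hat G=G$ for $y\notin Y_0$. As $\psi$ has no local maximum, every component of a set $\{y\in Y:\psi(y)>c\}$ meets $Y\setminus Y_0$. Testing in $x$ against functions of small support and using unique continuation in $y$, we conclude that $P_1\hat G=0$, that $\hat G=G$ for $x\notin X_0$, and that the extensions for different $\eps$ agree. Interior estimates give the pointwise bound on $\mathcal U_{4\eps}$.
\end{proof}

\subsection{Reaching a thin tube}

Dilate so that $N=B(x_0,5)$. Say that $y_1\in N\setminus\{x_0\}$ is \emph{reached} if there are disjoint balls $X',Y'$ about $x_0,y_1$ and a joint solution on $X'\times Y'$ that equals $G$ for $x\in B$. By unique continuation in $x$, such extensions agree on overlaps. Points of $B$ are reached.

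Suppose that $y_1$ is reached and $\overline B(y_1,2a)\subset N\setminus\{x_0\}$. We claim that $y_2=y_1+t\theta$ is reached for $|\theta|=1$ and $0<t<a$. Let $c$ be the center of $B$. For small $d$ and $e<t/2$, take
\begin{gather*}
X=B(x_0,2d),\quad X_0=\overline B(x_0,d),\quad Y=\{e<|y-y_1|<2a\},\quad Y_0=\{2e\le|y-y_1|\le\tfrac32a\},\\
\phi(x)=\frac{(x_0-c)\cdot(x-c)}{|x-c|^2}-1,\qquad \psi(y)=\kappa\Big(\frac{\theta\cdot(y-y_1)}{|y-y_1|^2}-\frac1a\Big).
\end{gather*}
The set $\{\phi\ge0\}$ is the ball with diameter $[c,x_0]$, which lies in $B\cup\{x_0\}$. Let $(x,y)\in\mathcal U_0\setminus(X_0\times Y_0)$. If $\kappa>0$ is small, then either $x$ lies in a fixed compact subset of $B$, or $|y-y_1|<2e$. So $G$ is defined and bounded on this set. Since $(x_0,y_2)\in\mathcal U_0$, Lemma \ref{l:prod} gives an extension near that point. By unique continuation in $y$, it equals $G$ for $x\in B$. This proves the claim.

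By connectedness, all of $N\setminus\{x_0\}$ is reached. By compactness and symmetry, there is $d\in(0,1)$ such that $G$ extends to a neighborhood of
\begin{equation}\label{e:shell}
\overline B(x_0,d)\times\{1\le|y-x_0|\le4\}
\end{equation}
and of the same set with $x$ and $y$ exchanged.

Let $B(c_\delta,\delta)\subset B$ be tangent to $\p B$ at $x_0$, with $\delta<d/2$. From now on we use the coordinate $\delta(x-c_\delta)/|x-c_\delta|^2$ in both variables, and again call it $x$ or $y$. In these coordinates:
\begin{itemize}
\item $|x_0|=1$, and the coefficients are smooth on $|x|\ge\delta/3$;
\item $G$ is given off the diagonal when $|x|>1$ or $|y|>1$;
\item by \eqref{e:shell}, $G$ is defined when one variable has norm in $[\delta/3,\delta/2]$ and the other has norm at least $2\delta/d$.
\end{itemize}
A distribution has locally finite order, so rescaled interior estimates give
\begin{equation}\label{e:known}
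|G(x,y)|\le C|x-y|^{-C}\qquad\text{for }\tfrac32\le|x|,|y|\le6 .
\end{equation}

Put $C_1=1+2/d$. For unit vectors $\theta$, apply Lemma \ref{l:prod} with
\[
X=Y=\{\delta/3<|x|<6\},\qquad X_0=Y_0=\{\delta/2\le|x|\le2\},\qquad\phi+\psi=\theta\cdot(y-x)-C_1\delta .
\]
The extensions for two directions $\theta,\theta'$ agree. Indeed, we can move $y$ out to $|y|>2$ along a line orthogonal to both, with $|y|$ increasing, and use unique continuation in $y$. The same argument, in $y$ or in $x$, shows that they agree with the given $G$ when $|x|>1$ or $|y|>1$. So $G$ extends to $\{(x,y)\in X\times Y:|x-y|>C_1\delta\}$.

The constant $C_1$ does not depend on $\delta$. We fix $\delta$ with $2C_1\delta\le M_0^{-9}$, where $M_0\geq128$ is an absolute power of $2$ chosen below.

\subsection{Shrinking the tube}

For $M=M_0,2M_0,4M_0,\dots$, put $R_M=\frac12-\frac{30}M$. We show by induction that $G$ extends, with a bound $K_M$, to
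\[
\{R_M<|x|<5,\ M^{-9}<|x-y|<\tfrac1{10}\}.
\]
The case $M=M_0$ has just been proved. Assume the statement for $M$, and put
\[
h=M^{-3},\qquad\eta=Mh^2=M^{-5},\qquad r_t(x)=M^{-9}\exp\big(t-M(|x|^2-(R_M+4h)^2)\big),
\]
\[
\mathcal D_t=\{R_M<|x|<5,\ \min(M^{-9},r_t(x))<|x-y|<\tfrac1{10}\}.
\]
Thus $G$ is defined on $\mathcal D_{25M}$. We lower $t$ to $0$ in $100M^6$ steps of size $\eta/4$.

Consider the step from $t$ to $t'=t-\eta/4\ge0$, and a point $x_1$ over which the domain grows. Then $r_{t'}(x_1)<M^{-9}$, so $|x_1|>R_M+4h$. If $|x_1|>2$, then \eqref{e:known} already bounds $G$ by $e^{CM}$ at the new points. Otherwise, replace $x,y$ by $x_1+hx$, $x_1+hy$. The radius $r_t$ becomes
\[
re^{2b\cdot x-\eta|x|^2},\qquad b=-Mhx_1,\quad |b|\le2M^{-2},\quad e^{-26M}\le r\le2M^{-6}.
\]
Take $X=Y=B(0,3)$ and $X_0=Y_0=\overline B(0,2)$. We use the M\"obius maps
\[
m_b(x)=\frac{x+|x|^2b}{1+2b\cdot x+|b|^2|x|^2},
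\]
whose conformal factor is the reciprocal of the denominator. For $|\theta|=1$, put $c=|b|^2\theta-2(b\cdot\theta)b$ and
\[
\mathcal U^\theta=\{(x,y)\in X\times Y:\theta\cdot m_b(y)-\theta\cdot m_{b+rc}(x)>r(1-\eta/2)\}.
\]

We claim that $\mathcal U^\theta\setminus(X_0\times Y_0)\subset\mathcal D_t$. Let $(x,y)\in X\times Y$ lie neither in $X_0\times Y_0$ nor in $\mathcal D_t$. Then $|x|\ge1$ and $|y-x|\le re^{2b\cdot x-\eta}$. With $p(x)=2(b\cdot x)^2-|b|^2|x|^2$, Taylor expansion gives
\begin{align*}
\theta\cdot\big(m_b(y)-m_b(x)\big)&\le re^{-\eta}(1+p(x))+O(r|b|^3+r^2),\\
\theta\cdot\big(m_{b+rc}(x)-m_b(x)\big)&=r\big((\theta\cdot c)|x|^2-2(c\cdot x)(\theta\cdot x)\big)+O(r|b|^3).
\end{align*}
The vector $c$ was chosen so that
\[
(\theta\cdot c)|x|^2-2(c\cdot x)(\theta\cdot x)-p(x)=2\det(b,\theta,x)^2\ge0,
\]
as one checks by expanding the Gram determinant. Subtracting, we get
\[
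\theta\cdot m_b(y)-\theta\cdot m_{b+rc}(x)\le r\big(1-\eta+O(M^{-6})\big).
\]
The implied constants are absolute, so the claim holds if $M_0$ is large.

Lemma \ref{l:prod} now extends $G$ to each $\mathcal U^\theta$. If $r(1-\eta/4)\le|y|\le r$ and $\theta=y/|y|$, then $(0,y)$ satisfies the inequality defining $\mathcal U^\theta$ with a margin of $r\eta/8$. This covers all new points over $x_1$.

These extensions are compatible. Fix $x$ near $0$ and use $m_b(y)$ as a coordinate on $Y$. The fibers of the sets $\mathcal U^\theta$ are cut out by half-spaces that do not contain $m_b(x)$. The fiber of $\mathcal D_t$ is the complement of a small ball that does contain it. A point moving radially away from $m_b(x)$ stays in any of these fibers until it has left $m_b(Y_0)$. Unique continuation in $y$ therefore gives agreement. Extensions made near different points $x_1$ also agree, since the fibers of $\mathcal D_{t'}$ are connected.

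The rescaled coefficients are uniformly bounded, and the weights lie in a compact family. So each step multiplies the bound by at most $C(r\eta)^{-C}\le e^{CM}$. We reach $\mathcal D_0$ with the bound $K_{2M}=K_M\exp(CM^7)$, where we take $K_{M_0}\geq1$. For $|x|>R_{2M}$ we have $r_0(x)\le e^{-7}M^{-9}<(2M)^{-9}$. This closes the induction, and $K_M\le\exp(CM^7)$.

For $|x|\ge0.6$ we also have $r_0(x)\le e^{-M/10}$. Hence $G$ extends up to the diagonal there, and
\begin{equation}\label{e:quasi}
|G(x,y)|\le\exp\big(C\big|\log|x-y|\big|^7\big),\qquad0.6<|x|<5,\quad0<|x-y|<\tfrac1{10}.
\end{equation}
Near $(x_0,x_0)$, this extension agrees with the given kernel on $\mathcal X$, by unique continuation in one variable at a time.

\subsection{Polynomial growth}

Put $w=(x+y)/2$, $z=y-x$ and $g(w,z)=G(x,y)$. For $0.7\le|w|\le4$ and $0<|z|\le\frac1{20}$, the difference and the sum of the two equations read
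\begin{equation}\label{e:sys}
\nabla_w\cdot\nabla_zg=\mathcal B_1g,\qquad(\Delta_z+\tfrac14\Delta_w)g=\mathcal B_2g .
\end{equation}
Here $\mathcal B_1,\mathcal B_2$ are first-order matrix operators whose coefficients are smooth, also at $z=0$. We first show that derivatives in $w$ cost no powers of $|z|$.

\begin{lemma}\label{l:tang}
Let $0<\kappa<\frac1{100}$, $0.8\le|w_1|\le3$ and $0<|z_1|\le\frac1{40}$. Suppose that $|g|\le K|z|^{-2}$ for $|w-w_1|<\kappa$ and $(1-\kappa)|z_1|<|z|<\frac1{20}$. Then
\[
|\p_w^\alpha\p_z^\beta g(w_1,z_1)|\le C\kappa^{-C}K|z_1|^{-2-|\beta|},
\]
where $C$ depends only on $\alpha$, $\beta$ and the coefficients.
\end{lemma}

\begin{proof}
Let $v(w,z)$ be smooth on $|z|\ge a$, with bounded support. Then
\begin{equation}\label{e:hardy}
\|\nabla_wv\|_{L^2(|z|>a)}\le2\big\||z|\,\nabla_w\cdot\nabla_zv\big\|_{L^2(|z|>a)} .
\end{equation}
Indeed, take the Fourier transform in $w$ and put $e=\xi/|\xi|$. The integral of $e\cdot\nabla_z\big((e\cdot z)|\hat v|^2\big)$ over $|z|>a$ is nonpositive. So $\|\hat v\|\le2\||z|\,e\cdot\nabla_z\hat v\|$, which gives \eqref{e:hardy}.

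For $\frac12\le s\le1$, let $D_s=\{|w-w_1|<s\kappa,\ (1-s\kappa)|z_1|<|z|<(1+s)/40\}$. Then $\|g\|_{L^2(D_1)}\le CK|z_1|^{-1/2}$. Fix $s''<s'<s$. Caccioppoli's inequality for the second equation of \eqref{e:sys} gives
\[
\big\||z|\nabla_{w,z}g\big\|_{L^2(D_{s'})}\le C\kappa^{-1}\|g\|_{L^2(D_s)}.
\]
Apply \eqref{e:hardy} to $g$, cut off in $w$ and at the outer radius in $z$. No cutoff is needed at the inner radius. The first equation of \eqref{e:sys} then gives $\|\nabla_wg\|_{L^2(D_{s''})}\le C\kappa^{-2}\|g\|_{L^2(D_s)}$.

The pair $(g,\nabla_wg)$ solves a system of the form \eqref{e:sys}, so we may iterate. We obtain
\[
\|\p_w^\alpha g\|_{L^2(D_{1/2})}\le C\kappa^{-C}K|z_1|^{-1/2}\qquad\text{for all }\alpha.
\]
By Sobolev embedding in $w$, the same bound holds for $\p_w^\alpha g(w_1,\cdot)$ in $L^2(B(z_1,\kappa|z_1|/2))$. Now regard the second equation of \eqref{e:sys} and its $w$-derivatives as elliptic equations in $z$. Rescaled interior estimates on that ball finish the proof.
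\end{proof}

Let $\Lambda$ act on spherical harmonics of degree $k$ on $S^2$ as multiplication by $k+1$. Then $\|\Lambda f\|_{L^2}$ is equivalent to $\|f\|_{H^1}$. Define the vector operator $\mathcal S=\nabla_\theta-\theta\Lambda$, where $\theta\in S^2$.

\begin{lemma}\label{l:ang}
For $M>0$ and $v\in C_c^\infty(\RR^3\times S^2)$,
\[
M\|\Lambda v\|^2_{L^2}\le\|\mathcal S\cdot(\nabla_w-2Mw\Lambda)v\|^2_{L^2}.
\]
\end{lemma}

\begin{proof}
Identify spherical harmonics of degree $k$ with homogeneous harmonic polynomials $H$. Then $\mathcal S_jH=(z\cdot z)\p_jH-(2k+1)z_jH$, which is harmonic of degree $k+1$. By orthogonality, we may assume that $v$ has a single degree $k$.

Let $\zeta$ be a rotation of $(1,i,0)$. At $z=\zeta$, the polynomial inside the norm on the right equals $-(2k+1)Dv(w,\zeta)$, where $D=\zeta\cdot(\nabla_w-2M(k+1)w)$. Since $[D^*,D]=8M(k+1)$, we have $\|Df\|^2\ge8M(k+1)\|f\|^2$.

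By Schur's lemma, the average of $|H(\zeta)|^2$ over rotations is $\gamma_k\|H\|^2_{L^2(S^2)}$, with $\gamma_k>0$. For $H_k=(z_1-iz_2)^k$, we have $|H_{k+1}(\zeta)|\le2|H_k(\zeta)|$ and $\|H_{k+1}\|^2=\frac{2k+2}{2k+3}\|H_k\|^2$. So $\gamma_{k+1}\le6\gamma_k$. Averaging over rotations bounds the right side of the lemma below by $\frac86M(k+1)(2k+1)^2\|v\|^2$, which suffices.
\end{proof}

We now improve \eqref{e:quasi}. Let $j$ be a constant to be chosen, and let $M$ be an integer that is large depending on $j$. The constants $C$ below do not depend on $j$ or $M$. Put $r_*=M^{-j}$, $\eps=M^{-8}$ and $\kappa=M^{-10}$. For $t\ge0$, define
\begin{gather*}
s_t(w)=r_*e^{t-M(|w|^2-0.64)},\qquad
\mathcal R_t=\{0.7\le|w|\le4,\ \min(r_*,s_t(w))\le|z|\le\tfrac1{20}\},\\
m(t)=\sup_{\mathcal R_t}|z|^2e^{2M|w|^2}|g| .
\end{gather*}
On $\mathcal R_0$ we have $|z|\ge e^{-17M}$, so $m(0)\le\exp(CM^7)$. By \eqref{e:known}, \eqref{e:quasi} and interior estimates,
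\begin{equation}\label{e:edge}
|g|+|\nabla g|\le e^{CM}\quad\text{on the part of $\mathcal R_0$ where $|w|\ge2$ or $|z|\ge e^{-2}r_*$.}
\end{equation}
We claim that, for a suitable $j$,
\begin{equation}\label{e:iter}
m(t)\le e^{CM}+\tfrac12m(t-\eps),\qquad\eps\le t\le1 .
\end{equation}

Write $m_-=m(t-\eps)$. Let $(w_1,z_1)\in\mathcal R_t$ be a point not covered by \eqref{e:edge}. Then $|z_1|=s_{t'}(w_1)$ for some $t'\ge t$. Choose a cutoff $\chi(w)$ with $|\nabla\chi|\le CM$ that equals $1$ where $s_{t'}\le e^{-2}r_*$ and $|w|\le2$, and is supported where $s_{t'}\le e^{-1}r_*$ and $|w|\le3$. Then $\chi(w_1)=1$, and $|w|>0.8$ on $\supp\chi$. Since $M\kappa\ll\eps$, Lemma \ref{l:tang} applies at every $(w,z)$ with $w\in\supp\chi$ and $s_{t'}(w)\le|z|\le\frac1{40}$, with $K=2m_-e^{-2M|w|^2}$.

At these points write $z=s\theta$, let $\|\cdot\|$ be the norm of $L^2(S^2)$, and put $f=(s\p_s+\Lambda)g$. Then
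\[
(s\p_s-\Lambda+1)f=s^2\Delta_zg=s^2(\mathcal B_2g-\tfrac14\Delta_wg).
\]
By Lemma \ref{l:tang}, the right side and its first derivatives in $w$ and $\theta$ are at most $M^CK/s$. Since $\Lambda-1\ge0$, we get $s\p_s\|f\|\ge-M^CK/s$, and the same inequality for $\Lambda f$ and $\nabla_wf$. Integrating inward from $s=\frac1{40}$ gives
\begin{equation}\label{e:f}
\|\Lambda f\|+\|\nabla_wf\|\le M^CK/s .
\end{equation}
This is one power of $s$ better than the bound for $g$. As $s\nabla_zg=\mathcal Sg+\theta f$, the first equation of \eqref{e:sys} now gives
\begin{equation}\label{e:Sg}
\|\mathcal S\cdot\nabla_wg\|\le C\|\Lambda g\|+M^CK/s .
\end{equation}

Define $v(w,\theta)=s_{t'}(w)^2e^{2M|w|^2}g(w,s_{t'}(w)\theta)$. The factor in front of $g$ is constant. By the chain rule, $(\nabla_w-2Mw\Lambda)v$ is that constant times $\nabla_wg-2Mwf$. So Lemma \ref{l:tang}, \eqref{e:f} and \eqref{e:Sg} give a constant $C_2$ such that, on $\supp\chi$,
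\[
|\nabla_{w,\theta}(\chi v)|\le M^{C_2}m_-,\qquad
\|\mathcal S\cdot(\nabla_w-2Mw\Lambda)v\|\le C\|\Lambda v\|+M^{C_2}r_*m_- .
\]
Apply Lemma \ref{l:ang} to $\chi v$. The term $C\|\Lambda v\|$ is absorbed because $M$ is large. The terms containing $\nabla\chi$ are controlled by \eqref{e:edge}. Hence
\[
\|\chi v\|_{L^2(\RR^3\times S^2)}\le e^{CM}+CM^{C_2-j}m_- .
\]
Averaging over a ball of radius $\sigma<1$ in this five-dimensional manifold gives
\[
\|\chi v\|_\infty\le\sigma\|\nabla(\chi v)\|_\infty+C\sigma^{-5/2}\|\chi v\|_{L^2}.
\]
Take $\sigma=M^{-C_2-1}$ and $j=4C_2+4$. Then $\|\chi v\|_\infty\le e^{CM}+CM^{-1}m_-$. Evaluating at $(w_1,z_1/|z_1|)$ proves \eqref{e:iter}.

Iterating \eqref{e:iter} $M^8$ times, we find
\[
m(1)\le2e^{CM}+2^{-M^8}\exp(CM^7)\le3e^{CM}.
\]
The set $\mathcal R_1$ contains $\{0.9\le|w|\le4,\ e^{-M/10}\le|z|\le\frac1{20}\}$. Choosing $M=\lceil10|\log|z||\rceil$ gives $|g|\le C|z|^{-C}$ for $0.9\le|w|\le4$ and small $z\neq0$. Since $|x_0|=1$, Proposition \ref{p:cont} follows. \qed

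\end{document}
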